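\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zhat}{\widehat{\ZZ}}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
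\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Open images for elliptic curves over number fields in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a non-CM elliptic curve over a number field $K$, and let $G_E\subseteq\GL_2(\Zhat)$ be the image of Galois acting on its torsion points. Zywina gave a practical method for finding $G_E$ when $K=\QQ$. It comes with no bound on its running time, and it leaves to ad hoc arguments the counterexamples to Serre uniformity and the unknown rational points of certain modular curves. We prove that one deterministic algorithm computes $G_E$ for every $K$ and every $E$, in time polynomial in the length $n$ of the input. No conjecture is assumed. For $K=\QQ$ we obtain time $O(n^{5+\eps})$. In bounded degree the time is $O(n^{1+\eps})$ for curves whose exceptional primes lie below a given bound. The output determines the index of $G_E$, its intersection with $\SL_2(\Zhat)$ and its conjugacy class in polynomial time. In contrast, finding the level of $G_E$ is exactly as hard as finding the largest squarefree divisor of an integer.
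\end{abstract}

\maketitle

\section{Introduction}

\subsection{Computing Serre's open image}

Let $E$ be an elliptic curve over a number field $K$ of degree $d$. After a choice of bases, the action of $\Gal_K:=\Gal(\overline K/K)$ on the torsion of $E$ is given by a representation
\[
\rho_E\colon \Gal_K\to\GL_2(\Zhat).
\]
Its image $G_E$ is well defined up to conjugacy. We always assume that $E$ has no complex multiplication over $\overline K$. Serre \cite{Se72} proved that the index $I_E:=[\GL_2(\Zhat):G_E]$ is then finite. Call a prime $\ell$ \defi{exceptional} if the image of $G_E$ modulo $\ell$ does not contain $\SL_2(\FF_\ell)$.

Zywina \cite{Zy22} showed how to compute $G_E$ for $K=\QQ$ by locating $E$ on a precomputed finite list of modular curves. His procedure is automatic when $E$ satisfies the conjectured answer to Serre's uniformity question and does not give a new rational point on one of the curves of genus at least $2$ in the list. Other curves are treated individually \cite[\S\S10, 12]{Zy22}. The procedure uses the primes of bad reduction, and no complexity bound is given for it. Our aim is an algorithm with no excluded curves, valid over all number fields, whose running time is provably polynomial.

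The input consists of a monic irreducible $f\in\ZZ[t]$ with $K=\QQ[t]/(f)$ and an equation $y^2=x^3+ax+b$ with $a,b\in\ZZ[t]/(f)$. All coefficients are listed in binary, and $n$ denotes the total length. In particular, $d\le n$. Time is measured in bit operations.

\subsection{Presentations of open subgroups}

An open subgroup of $\GL_2(\Zhat)$ is usually specified by its level and by generators modulo the level. The level of $G_E$ can be exponential in $n$, and Theorem~\ref{T:level} below shows that it is the wrong thing to ask for. We use a description modelled on that of \cite[\S1.5]{Zy22}, with an abelian field in place of a homomorphism on $\Zhat^\times$.

For $u\in\Zhat^\times$, let $\sigma_u$ be the automorphism of $\QQ^\ab$ that raises every root of unity to the power $u$.

\begin{definition}
A \defi{presentation} of an open subgroup $G\subseteq \GL_2(\Zhat)$ consists of an integer $N\ge1$, a subgroup $H\subseteq\GL_2(\ZZ/N\ZZ)$, a finite abelian extension $L/\QQ$ and a homomorphism $\varphi\colon H\to\Gal(L/\QQ)$ such that
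\[
G=\big\{g\in\GL_2(\Zhat):\ g\bmod N\in H\ \text{ and }\ \varphi(g\bmod N)=\sigma_{\det g}|_L\big\}.
\]
Here $N$ is written in unary, $H$ and $\varphi$ are given by tables, and $L$ is given by a monic integral polynomial together with its automorphisms.
\end{definition}

\begin{example}
Let $E/\QQ$ be a Serre curve, that is, $I_E=2$, and let $\Delta$ be its discriminant. A presentation of $G_E$ is given by $N=2$, $H=\GL_2(\FF_2)$, $L=\QQ(\sqrt\Delta)$ and the sign character $\varphi$. Up to a power of $2$, the level of $G_E$ is the product of the primes that divide $\Delta$ to an odd power.
\end{example}

\subsection{Main results}

\begin{thm}\label{T:main}
There is a deterministic algorithm that, given a number field $K$ and a non-CM elliptic curve $E/K$, computes a presentation of $G_E$ in time $n^{O(1)}$.
\end{thm}

The field is part of the input, so the bound is also polynomial in its degree. The next statement shows that a presentation answers the usual questions about $G_E$.

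\begin{cor}\label{C:invariants}
The exceptional primes, the index $I_E$ and the group $G_E\cap\SL_2(\Zhat)$ can be computed in deterministic polynomial time. So can the agreeable closure of $G_E$, in the sense of \cite{Zy22}, when $K=\QQ$. Given $E_1/K_1$ and $E_2/K_2$, one can decide in deterministic polynomial time whether $G_{E_1}$ is conjugate to $G_{E_2}$, and whether it is conjugate to a subgroup of $G_{E_2}$.
\end{cor}

The exponent in Theorem~\ref{T:main} is very large. Over $\QQ$, a different treatment of the large primes gives a small one. The result includes any counterexamples to Serre uniformity.

\begin{thm}\label{T:Q}
For every $\eps>0$, there is a deterministic algorithm that computes a presentation of $G_E$ for every non-CM elliptic curve $E/\QQ$ in time $O(n^{5+\eps})$.
\end{thm}

The best one could hope for is a running time close to that of reading the input. The only obstacle is the search for large exceptional primes.

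\begin{thm}\label{T:linear}
There is a deterministic algorithm that, given $K$, $E$ and an upper bound $B\geq 2$ for the exceptional primes of $E$, computes a presentation of $G_E$ in time $O_\eps\big((dBI_E)^{O(1)}n^{1+\eps}\big)$ for every $\eps>0$. When $d$ and $B$ are bounded, its running time is $O(n^{1+\eps})$.
\end{thm}

\begin{remark}
Over $\QQ$, one may take $B=37$ whenever the denominator of $j_E$ is not an $\ell$-th power for any prime $\ell>37$. This follows from the Tate curve and Theorem~\ref{T:known}(i) below. We do not prove the bound $O(n^{1+\eps})$ for all curves. Turcas \cite{Tu} shows that the Bombieri--Lang conjecture gives a value of $B$ depending only on $d$, and he reports an announcement by Alp\"oge, without proofs, of an explicit value. With any such value, Theorem~\ref{T:linear} gives time $O(n^{1+\eps})$ for all curves over fields of bounded degree. We use neither statement.
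\end{remark}

Finally we account for our choice of output. Let $\rad(t)$ be the largest squarefree divisor of an integer $t\geq1$. No polynomial-time algorithm for computing it is known.

\begin{thm}\label{T:level}
Computing the level of $G_E$ from $K$ and $E$ is equivalent, under deterministic polynomial-time reductions, to computing $\rad(t)$ from $t$. The same holds if we fix $K=\QQ$.
\end{thm}

\subsection{Some related results}

Brau \cite{Br} pointed out that $G_E$ is computable over $\QQ$. His algorithm works with the division field at the level of $G_E$, which may have exponential degree. Zywina \cite{Zy24} extended the method of \cite{Zy22} to a fixed number field, for curves that have no large exceptional prime and whose $j$-invariant avoids a finite set. Assuming GRH, Sutherland \cite{Su} gave probabilistic algorithms for the images modulo primes, up to local conjugacy. They run in polynomial time, and the Monte Carlo version in quasi-linear time. An algorithm for the $\ell$-adic images over $\QQ$ is given in \cite{RSZ}. We know of no earlier polynomial bound for computing $G_E$, even over $\QQ$. Our algorithms are not meant to compete with \cite{Zy22} in practice.

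Our Diophantine input consists of bounds for $I_E$ that descend from the work of Masser and W\"ustholz \cite{MW}. We use that of Lombardo \cite{Lo} in general. Over $\QQ$ we use that of Bisatt, Furio and Lombardo \cite{BFL}, which refines \cite{Fu}.

\subsection{Overview}

In \S\ref{S:cyc} we read off a presentation from a finite extension $F/K$ that is large enough to detect $G_E\cap\SL_2(\Zhat)$. In \S\ref{S:groups} we show that a division field of level polynomial in $I_E$ will do, and that one can recognize when it has been reached. The computations in $F$ are described in \S\ref{S:fields}, and Theorems~\ref{T:main} and~\ref{T:linear} are proved in \S\ref{S:general}. Theorem~\ref{T:Q} is proved in \S\ref{S:Q}. There we detect non-split Cartan images by a numerical test of low precision, and we replace their division fields by subfields of degree at most $24$. Corollary~\ref{C:invariants} and Theorem~\ref{T:level} are proved in \S\ref{S:use}.

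\subsection{Notation}

The letters $\ell$ and $p$ denote primes. Put $\ZZ_M:=\prod_{\ell\mid M}\ZZ_\ell$. We regard $\GL_2(\ZZ_M)$ as the subgroup of $\GL_2(\Zhat)$ whose other components are trivial. For a group $G$ of matrices, $G_M$ is its projection to $\GL_2(\ZZ_M)$ and $G(M)$ is its image modulo $M$. The closed commutator subgroup of $G$ is $G'$. Put
\[
\Gamma(M):=\ker\big(\SL_2(\ZZ_M)\to\SL_2(\ZZ/M\ZZ)\big),\qquad u(x):=\mat1x01.
\]
Implied constants may depend on $\eps$, whose value may change from line to line. Exponents written $O(1)$ are absolute.

\section{The cyclotomic constraint}\label{S:cyc}

The following lemma is a variant of the construction in \cite[\S1.5]{Zy22}. It does not need the equality $G_E\cap\SL_2(\Zhat)=G_E'$, which can fail when $K\ne\QQ$.

Let $W$ be an open subgroup of $\GL_2(\Zhat)$ normalized by $G_E$. Let $F$ be the fixed field of $\rho_E^{-1}(W)$ and put $L:=F\cap\QQ^\ab$. We have a homomorphism
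\[
\varphi\colon G_EW\to G_EW/W\cong\Gal(F/K)\to\Gal(L/\QQ).
\]

\begin{lemma}\label{L:presentation}
If $W\cap\SL_2(\Zhat)\subseteq G_E$, then $G_E=\{g\in G_EW:\varphi(g)=\sigma_{\det g}|_L\}$. Hence for any multiple $N$ of the level of $W$, the data $N$, $(G_EW)(N)$, $L$ and $\varphi$ form a presentation of $G_E$.
\end{lemma}

\begin{proof}
By the Weil pairing and the Kronecker--Weber theorem, each $\tau\in\Gal_K$ acts on $\QQ^\ab$ as $\sigma_{\det\rho_E(\tau)}$. So the elements of $G_E$ satisfy the condition.

Conversely, suppose that $g\in G_EW$ satisfies it. After multiplying by an element of $G_E$, we may assume that $g\in W$. Then $\sigma_{\det g}$ fixes $L$. The restriction map $\Gal_F\to\Gal(\QQ^\ab/L)$ is surjective, so $\det g=\det\rho_E(\tau)$ for some $\tau\in\Gal_F$. Now $\rho_E(\tau)^{-1}g$ lies in $W\cap\SL_2(\Zhat)$, and hence $g\in G_E$.
\end{proof}

\section{Some group theory}\label{S:groups}

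The facts in this section are standard; compare \cite[IV, \S3.4]{Se68} and \cite[\S7]{Zy22}. We include proofs since the size of the bounds matters.

\begin{lemma}\label{L:frattini}
Let $M$ be divisible by $4$, put $R:=\rad(M)$, and let $H$ be a closed subgroup of $\SL_2(\ZZ_M)$.
\begin{enumerate}
\item[(i)] If $H(MR)$ contains the image of $\Gamma(M)$ modulo $MR$, then $H\supseteq\Gamma(M)$.
\item[(ii)] If $H$ contains every $\SL_2(\ZZ_M)$-conjugate of $u(M)$, then $H\supseteq\Gamma(M)$.
\item[(iii)] We have $\Gamma(M)'\supseteq\Gamma(2M^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The group $\Gamma(M)$ is a product of pro-$\ell$ groups for distinct $\ell$, so $H\cap\Gamma(M)$ is the product of its projections. If $\ell^e$ exactly divides $M$, then the projection at $\ell$ maps onto $\Gamma(\ell^e)/\Gamma(\ell^{e+1})$. For $i\ge e$ we have $(I+\ell^iA)^\ell\equiv I+\ell^{i+1}A\pmod{\ell^{i+2}}$. By induction the projection is dense in $\Gamma(\ell^e)$, and it is closed.

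(ii) The conjugates include $I+MA$ for $A=\mat0100$, $\mat00{-1}0$ and $\mat{-1}1{-1}1$. These three matrices span the integral matrices of trace $0$, so (i) applies.

(iii) The commutator of $\operatorname{diag}(1+M,(1+M)^{-1})$ and $u(M)$ is $u(2M^2(1+M/2))$, and $1+M/2$ is a unit of $\ZZ_M$. Thus $u(2M^2)\in\Gamma(M)'$. Since $\Gamma(M)'$ is normal in $\SL_2(\ZZ_M)$, we conclude by (ii).
\end{proof}

The first assertion of the next lemma is a form of Larcher's theorem on cusp widths \cite{Lar}.

\begin{lemma}\label{L:width}
Let $R$ be even and squarefree, and let $G$ be an open subgroup of $\GL_2(\ZZ_R)$ of index $i$. There is an integer $1\le w\le i$, dividing a power of $R$, such that $G$ contains every $\SL_2(\ZZ_R)$-conjugate of $u(w)$. Moreover, $G''\supseteq\Gamma(2^7R^4w^4)$.
\end{lemma}

\begin{proof}
For $\gamma\in\SL_2(\ZZ_R)$, the group $\{x\in\ZZ_R:\gamma u(x)\gamma^{-1}\in G\}$ has some index $w_\gamma\le i$ in $\ZZ_R$, so it equals $w_\gamma\ZZ_R$. Its intersection with the factor $\ZZ_\ell$ depends only on the component $\gamma_\ell$. Choose every $\gamma_\ell$ so that the $\ell$-adic valuation of $w_\gamma$ is maximal. The resulting integer $w$ is at most $i$ and is divisible by all the $w_\gamma$. Lemma~\ref{L:frattini}(ii) now gives $G\supseteq\Gamma(2Rw)$, and we apply Lemma~\ref{L:frattini}(iii) twice.
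\end{proof}

\begin{lemma}\label{L:big}
If $\ell\ge7$ is not exceptional, then $G_E\supseteq\SL_2(\ZZ_\ell)$.
\end{lemma}

\begin{proof}
Put $V:=G_E\cap\GL_2(\ZZ_\ell)$. The quotient $G_E/V$ embeds in $\prod_{p\ne\ell}\GL_2(\ZZ_p)$. By Dickson's classification, the simple group $\PSL_2(\FF_\ell)$ is not a subquotient of this product. So the normal subgroup $V(\ell)$ of $G_E(\ell)$ is not scalar, and therefore it contains $\SL_2(\FF_\ell)$. Then $V'$ is a closed subgroup of $\SL_2(\ZZ_\ell)$ that maps onto $\SL_2(\FF_\ell)$. It equals $\SL_2(\ZZ_\ell)$ by \cite[IV, Lemma 3]{Se68}.
\end{proof}

\section{Computing with division fields}\label{S:fields}

Consider a procedure whose input consists of at most $D$ rational numbers of at most $\beta$ bits each. We call it \defi{fast} if it takes time $O(D^{O(1)}\beta^{1+\eps})$ and returns $D^{O(1)}$ rational numbers of $D^{O(1)}\beta$ bits. A composition of a bounded number of fast procedures is fast.

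\begin{lemma}\label{L:tools}
There are fast deterministic procedures for linear algebra over $\QQ$, for arithmetic in a number field, for factoring a polynomial over a number field, for adjoining a root of an irreducible polynomial, for listing the automorphisms of a number field, and for finding the fixed field of a group of automorphisms.
\end{lemma}

\begin{proof}
Only the dependence on $\beta$ needs comment. For linear algebra and arithmetic, use fraction-free elimination with fast integer multiplication and gcd.

To factor a squarefree polynomial over $\QQ$, approximate its complex roots to $D^{O(1)}\beta$ bits, which is fast \cite{Pa}. The method of \cite{KLL} recovers the minimal polynomial of a root by reducing $O(D)$ lattices of dimension $O(D)$, with entries of $D^{O(1)}\beta$ bits. This lattice reduction is fast by \cite{NSV}.

Factoring over a number field reduces to factoring over $\QQ$ by taking norms \cite{Lan}. The automorphisms of a field correspond to the linear factors of its defining polynomial. The remaining tasks need only linear algebra and a search for a primitive element among $D^{O(1)}$ small linear combinations of generators.
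\end{proof}

\begin{lemma}\label{L:abelian}
There is a fast deterministic procedure that computes $F\cap\QQ^\ab$ from a number field $F$.
\end{lemma}

\begin{proof}
The Galois closure of $F/\QQ$ may be too large to construct, so we avoid it. Factoring the defining polynomial of $F$ over $F$ writes $F\otimes_\QQ F$ as a product of fields $F_i$, each with two embeddings $\iota_i,\iota_i^*\colon F\to F_i$. One system of linear equations gives
\[
F_0:=\{x\in F:\iota_i(x)\in\iota_i^*(F)\text{ for all }i\}.
\]
The $F_i$ are the composita of $F$ with its conjugates, up to isomorphism over $F$. So $F_0$ is the intersection of all the conjugates of $F$, which is the largest subfield of $F$ that is Galois over $\QQ$. Now list $\Gal(F_0/\QQ)$ and take the fixed field of its commutator subgroup.
\end{proof}

\begin{lemma}\label{L:division}
Given $K$, $E$ and $m\ge2$, one can compute the field $F=K(E[m])$, a basis of $E[m]$, and the isomorphism $\Gal(F/K)\to G_E(m)$ in time $O((dm)^{O(1)}n^{1+\eps})$.
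\end{lemma}

\begin{proof}
The polynomial whose roots are the $x$-coordinates of the points of order $m$ has size $(dm)^{O(1)}n$. Adjoin one of its roots and then a $y$-coordinate, obtaining a point $P$. Factor the same polynomial over $K(P)$, and for each factor adjoin a point $Q$ in the same way. For at least one factor the $m^2$ points $iP+jQ$ are distinct, and then $F=K(P,Q)$.

At most four successive extensions were used to build $F$. The coordinates of the points $iP+jQ$ are roots of polynomials of size $(dm)^{O(1)}n$, so they also have size $(dm)^{O(1)}n$. Finally, list the automorphisms of $F$ over $K$ and locate the images of $P$ and $Q$ among the points $iP+jQ$.
\end{proof}

\section{Computing the image over a number field}\label{S:general}

Write $G:=G_E$. For an even squarefree integer $R$, put $i_R:=[\GL_2(\ZZ_R):G_R]\le I_E$.

\begin{prop}\label{P:climb}
Given $K$, $E$ and $R$, one can find an integer $M\le 2^7(Ri_R)^4$ with
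\[
4\mid M,\qquad \rad(M)=R,\qquad G_R''\supseteq\Gamma(M)
\]
in time $O((dRi_R)^{O(1)}n^{1+\eps})$. The index $i_R$ is bounded in terms of $d$ and $R$.
\end{prop}

\begin{proof}
Run through the multiples $M$ of $4$ with $\rad(M)=R$ in increasing order. For each one, compute $G(MR)$ by Lemma~\ref{L:division}. Stop when $G(MR)''$ contains the image of $\Gamma(M)$. The answer is correct by Lemma~\ref{L:frattini}(i), and the search stops within the stated range by Lemma~\ref{L:width}.

The index of $G_\ell$ in $\GL_2(\ZZ_\ell)$ is bounded in terms of $d$ and $\ell$; see \cite{CT} and \cite[Theorem 2.3]{CP}. The kernel of $G_R\to G(R)$ is the product of its $\ell$-adic projections, and each projection has index at most $R^4$ in $G_\ell$. This bounds $i_R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:linear}]
The algorithm has three steps.
\begin{enumerate}
\item Compute $G(\ell)$ for all $\ell\le B$. Let $R$ be the product of $2$, $3$, $5$ and the exceptional primes $\ell\ge7$.
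\item Find $M$ as in Proposition~\ref{P:climb}.
\item Compute $F=K(E[M])$, $L=F\cap\QQ^\ab$ and the map $\varphi\colon G(M)\cong\Gal(F/K)\to\Gal(L/\QQ)$. Return $M$, $G(M)$, $L$ and $\varphi$.
\end{enumerate}

Let $W$ be the kernel of reduction modulo $M$ on $\GL_2(\Zhat)$. By Lemma~\ref{L:big}, the closed group $G$ contains $\prod_{\ell\nmid R}\SL_2(\ZZ_\ell)$. Every element of $\Gamma(M)$ is the projection of an element of $G''\subseteq\SL_2(\Zhat)$, and the two differ by an element of this product. Hence
\[
G\supseteq\Gamma(M)\times\prod_{\ell\nmid R}\SL_2(\ZZ_\ell)=W\cap\SL_2(\Zhat).
\]
So the output is a presentation of $G$ by Lemma~\ref{L:presentation}.

Take $w\le i_R$ as in Lemma~\ref{L:width} for the group $G_R$. If $\ell\mid R$ and $\ell\nmid w$, then $G(\ell)$ contains all unipotent matrices, so $\ell$ is not exceptional. Therefore
\begin{equation}\label{E:product}
\prod_{\ell\text{ exceptional}}\ell\ \le\ I_E,
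\end{equation}
and $R\le30I_E$. The first time bound now follows from Lemmas~\ref{L:abelian} and~\ref{L:division} and Proposition~\ref{P:climb}. If $d$ and $B$ are bounded, then so are $R$, $i_R$ and $M$, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Lombardo \cite{Lo} gives explicit absolute constants $\gamma_1$ and $\gamma_2$ such that
\[
I_E\le\gamma_1\big(d\cdot\max\{1,h_F(E),\log d\}\big)^{\gamma_2},
\]
where $h_F(E)$ is the stable Faltings height. We have $d\le n$ and $h_F(E)\le h(j_E)/12+O(1)=O(n)$, with explicit constants. So we can write down an integer $B=n^{O(1)}$ with $I_E\le B$. By \eqref{E:product}, it also bounds the exceptional primes. Now apply Theorem~\ref{T:linear}.
\end{proof}

\section{Computing the image over $\QQ$}\label{S:Q}

In this section $K=\QQ$ and $G:=G_E$, and we take $\overline\QQ\subseteq\CC$. Let $S$ be the set of exceptional primes $\ell>37$.

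\subsection{Large exceptional primes}

\begin{thm}\label{T:known}
\begin{enumerate}
\item[(i)] For $\ell\in S$, there is a $k_\ell\ge1$ such that $G_\ell$ is the full inverse image of the normalizer of a non-split Cartan subgroup of $\GL_2(\ZZ/\ell^{k_\ell}\ZZ)$.
\item[(ii)] The curve $E$ has potentially good supersingular reduction at every $\ell\in S$.
\item[(iii)] We have $I_E\le C_\eps\max\{1,h(j_E)\}^{2+\eps}$ with an effective constant $C_\eps$.
\end{enumerate}
\end{thm}

\begin{proof}
For $\ell\in S$, the group $G(\ell)$ is the normalizer of a non-split Cartan subgroup. This is due to Serre, Mazur, Bilu--Parent--Rebolledo, Zywina, Le Fourn--Lemos and Furio--Lombardo; see \cite{FL}. The three statements are then Theorems 1.1, 1.3 and 1.2 of \cite{BFL}.
\end{proof}

Put $\Lambda:=\prod_{\ell\in S}\ell^{k_\ell}$. The index of $G_\ell$ is $\ell^{2k_\ell-1}(\ell-1)/2$, so $\Lambda^2\le3^{|S|}I_E$. For fixed $c$ we have $c^{|S|}=O(\Lambda^\eps)$. Hence we can write down an integer $B$ with
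\begin{equation}\label{E:Lambda}
\Lambda\le B=O(n^{1+\eps}),\qquad\text{and moreover}\quad 24^{|S|}=O(n^\eps).
\end{equation}

\subsection{Real periods and isogenous curves}\label{SS:periods}

Let $\Omega\subseteq\CC$ be the lattice with $g_2(\Omega)=-4a$ and $g_3(\Omega)=-4b$. Choose generators $\omega_1$ of $\Omega\cap\RR$ and $\omega_2$ of $\Omega\cap i\RR$. They span a sublattice of index at most $2$. We use them as a basis of the $\ell$-adic Tate module for every $\ell>37$. Complex conjugation then acts as $\iota:=\mat100{-1}$.

Let $m\le B$ be a power of a prime $\ell>37$. For a nonsquare $c\in(\ZZ/m\ZZ)^\times$, put
\[
J_c:=\mat0c10,\qquad N_c:=\{g\in\GL_2(\ZZ/m\ZZ):gJ_cg^{-1}=\pm J_c\}.
\]
Thus $N_c$ is the normalizer of the non-split Cartan subgroup $(\ZZ/m\ZZ)[J_c]^\times$. Let $\calP$ be the set of cyclic subgroups of order $m$ in $E[m]$. It has $\psi:=m(1+1/\ell)$ elements. Let $\tau_c$ be the permutation of $\calP$ induced by $J_c$.

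\begin{lemma}\label{L:candidates}
We have $G(m)\subseteq N_c$ if and only if $\tau_c$ commutes with the action of $\Gal_\QQ$. If $G(m)$ lies in the normalizer of a non-split Cartan subgroup, then this normalizer is one of the groups $N_c$.
\end{lemma}

\begin{proof}
Only scalars act trivially on $\calP$. So $g$ commutes with $\tau_c$ exactly when $gJ_cg^{-1}=\lambda J_c$ for a scalar $\lambda$, and determinants force $\lambda=\pm1$.

A non-split Cartan subgroup has the form $(\ZZ/m\ZZ)[J]^\times$, where $J^2$ is a nonsquare unit scalar. If its normalizer contains $\iota$, then $\iota J\iota=\pm J$. The plus sign would make $J$ diagonal, which is impossible. So $J$ is antidiagonal, and it is a scalar multiple of some $J_c$.
\end{proof}

For $T\in\calP$, let $\Omega_T\supseteq\Omega$ be the lattice with $\Omega_T/\Omega=T$. Put $a_T:=-m^3g_2(\Omega_T)/4$ and $b_T:=-m^3g_3(\Omega_T)/4$. V\'elu's formulas \cite{Ve} give
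\[
a_T=m^3\Big(a-5\sum_{P\in T-\{0\}}(3x_P^2+a)\Big),\qquad
b_T=m^3\Big(b-7\sum_{P\in T-\{0\}}(5x_P^3+3ax_P+2b)\Big).
\]
Since $m$ is odd, each $mx_P$ is an algebraic integer. So $a_T$ and $b_T$ are algebraic integers, and $\sigma(a_T)=a_{\sigma T}$ and $\sigma(b_T)=b_{\sigma T}$ for $\sigma\in\Gal_\QQ$. As $E$ is non-CM, the curves $E/T$ are pairwise non-isomorphic. Hence the pairs $(a_T,b_T)$ are distinct.

The nonzero vectors of $\Omega$ have length at least $2^{-O(n)}$, because the Eisenstein series $E_4$ and $E_6$ have no common zero, including at the cusp. Since $m\Omega_T\subseteq\Omega$, we can choose an integer $X=2^{O(n)}$ with
\[
X\ge\psi\qquad\text{and}\qquad X\ge|a_T|+\psi^2|b_T|\quad\text{for all }T.
\]
For $\kappa\ge n$, each $a_T$ and $b_T$ can be computed with error at most $2^{-\kappa}$ in time $O(\kappa^{1+\eps})$. Indeed, we find $\omega_1$ and $\omega_2$ by the arithmetic-geometric mean, reduce a basis of $\Omega_T$ in $O(\log n)$ steps, and evaluate theta constants as in \cite{Du}.

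\subsection{A rounding lemma}

As in Stauduhar's method \cite{St}, we test a candidate for the Galois group by checking that certain resolvents are close to integers. The cost is governed by the precision that makes the test conclusive. The next lemma keeps the precision at $O(\psi\log X)$ bits by testing a chain of repeated squares, so that integrality is established through quadratic relations alone.

Let $(r_T)_{T\in\calP}$ be algebraic integers with $|r_T|\le X$ and $\sigma(r_T)=r_{\sigma T}$ for all $\sigma\in\Gal_\QQ$. Put
\[
\Phi(Y):=\prod_T(Y-r_T)\in\ZZ[Y],\qquad \delta_T:=\prod_{U\neq T}(r_T-r_U).
\]
Note that $|\delta_T|\le X^{2\psi}$. Let $q$ be the least power of $2$ with $q\ge\psi$. For a permutation $\tau$ of $\calP$ and $e\in\{1,2,4,\dots,q\}$, put
\[
R_e(Y):=\sum_{T}r_{\tau T}^{\,e}\prod_{U\ne T}(Y-r_U).
\]
If $\tau$ commutes with $\Gal_\QQ$, then every $R_e$ lies in $\ZZ[Y]$. There is an approximate converse.

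\begin{lemma}\label{L:round}
Suppose that the $r_T$ are distinct. Suppose that every coefficient of every $R_e$ is within $\eta$ of an integer, where $\eta\le X^{-7\psi}$. Then there is a map $\upsilon\colon\calP\to\calP$ commuting with $\Gal_\QQ$ such that
\[
|\delta_T|\cdot|r_{\upsilon T}-r_{\tau T}|\le\eta X^\psi\qquad\text{for all }T.
\]
\end{lemma}

\begin{proof}
Round $R_e$ to a polynomial in $\ZZ[Y]$, and let $\lambda_{e,T}$ be the value of this polynomial at $r_T$. Put $\xi:=\eta X^\psi\le X^{-6\psi}$. Since $R_e(r_T)=\delta_Tr_{\tau T}^e$, we have
\begin{equation}\label{E:approx}
|\lambda_{e,T}-\delta_Tr_{\tau T}^{\,e}|\le\eta\psi X^{\psi-1}\le\xi.
\end{equation}
For $2e\le q$ we have $e<\psi$, and so
\[
|\lambda_{e,T}^2-\delta_T\lambda_{2e,T}|\le2X^{3\psi}\xi+\xi^2+X^{2\psi}\xi<1.
\]
As $T$ varies, the numbers $\lambda_{e,T}^2-\delta_T\lambda_{2e,T}$ are algebraic integers permuted by $\Gal_\QQ$. Therefore they all vanish. With $\beta_T:=\lambda_{1,T}/\delta_T$, induction gives $\lambda_{e,T}=\delta_T\beta_T^e$.

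In particular, $\delta_T\beta_T^q$ is integral. For $0\le i\le q$ we have $(\delta_T\beta_T^i)^q=\delta_T^{q-i}(\delta_T\beta_T^q)^i$, so $\delta_T\beta_T^i$ is integral too. Hence $\delta_T\Phi(\beta_T)$ is an algebraic integer.

If $|\beta_T|\le2X$, then \eqref{E:approx} with $e=1$ gives $|\delta_T\Phi(\beta_T)|\le\xi(3X)^{\psi-1}<1$. If $|\beta_T|>2X$, then \eqref{E:approx} with $e=q$ gives $|\delta_T\beta_T^q|\le2\xi$, and so
\[
|\delta_T\Phi(\beta_T)|\le|\delta_T|(2|\beta_T|)^\psi\le2^{\psi+1}\xi<1.
\]
The numbers $\delta_T\Phi(\beta_T)$ are also permuted by $\Gal_\QQ$, so they vanish. Thus $\beta_T=r_{\upsilon T}$ for a unique $\upsilon T\in\calP$. The map $\upsilon$ commutes with $\Gal_\QQ$ because $\sigma(\beta_T)=\beta_{\sigma T}$. The stated inequality is \eqref{E:approx} with $e=1$.
\end{proof}

To \defi{test $\tau$ with tolerance $\eta$}, we compute the coefficients of the $R_e$ with error at most $\eta/2$. We accept if each computed value is within $\eta/2$ of an integer. A permutation commuting with $\Gal_\QQ$ is always accepted, and an accepted one has all coefficients within $\eta$ of an integer.

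We compute $R_e$ as the numerator of $\sum_Tr_{\tau T}^e/(Y-r_T)$, adding the fractions along a balanced binary tree with fast multiplication. The tree has depth $O(\log\psi)$, and all coefficients in it are at most $X^{O(\psi)}$. So for $\eta\le X^{-7\psi}$, a working precision of $O(\log\psi\cdot\log\eta^{-1})$ bits suffices. One test therefore takes time
\begin{equation}\label{E:cost}
O\big((\psi\log\eta^{-1})^{1+\eps}\big).
\end{equation}

\subsection{Finding the $\ell$-adic images}

\begin{prop}\label{P:find}
The set $S$ and the groups $G_\ell$ for $\ell\in S$ can be computed in time $O(n^{5+\eps})$.
\end{prop}

\begin{proof}
Take $m=\ell$ with $37<\ell\le B$. Test every $\tau_c$ with tolerance $X^{-7\psi}$, once for $r_T=a_T$ and once for $r_T=b_T$. We claim that $\ell\in S$ if and only if some $\tau_c$ is accepted both times. If $\ell\in S$, such a $c$ exists by Theorem~\ref{T:known}(i) and Lemma~\ref{L:candidates}.

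Suppose that $\ell\notin S$. Then $\Gal_\QQ$ is $2$-transitive on $\calP$, so each of the families $(a_T)$ and $(b_T)$ is either constant or injective. They are not both constant, so we may let $(r_T)$ be an injective one. Suppose that $\tau_c$ is accepted for it. The stabilizer of $T$ fixes no other element of $\calP$, so the map $\upsilon$ of Lemma~\ref{L:round} is the identity. As $\prod_T\delta_T$ is a nonzero integer, some $T$ has $|\delta_T|\ge1$. For this $T$, the lemma gives $|r_T-r_{\tau_cT}|\le X^{-6\psi}$. However, $\tau_cT\ne T$ since $c$ is a nonsquare, and hence
\[
|r_T-r_{\tau_cT}|\ge|\delta_T|(2X)^{-\psi}\ge X^{-2\psi}.
\]
This contradiction proves the claim. By \eqref{E:cost}, each $c$ costs $O((\ell^2n)^{1+\eps})$. There are fewer than $\ell$ values of $c$, so we find $S$ in time $O((B^4n)^{1+\eps})=O(n^{5+\eps})$.

Now let $m\le B$ be a power of some $\ell\in S$. There are only $O(\log^2n)$ such $m$, so we can afford more precision. We first find an integer $0\le t\le\psi^2$ for which the numbers $r_T:=a_T+tb_T$ are distinct. A nonzero difference $b_T-b_U$ has at most $\psi^2$ conjugates, so its absolute value is at least $(2X)^{-\psi^2}$. With $O(\psi^2n)$ bits we can thus decide whether $b_T=b_U$. When $b_T\neq b_U$, we discard the integer nearest to an approximation of $-(a_T-a_U)/(b_T-b_U)$ with error less than $1/2$. Fewer than $\psi^2$ integers are discarded, and any remaining $t$ will do. This takes time $O((\psi^4n)^{1+\eps})$.

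Since $\prod_T\delta_T$ is a nonzero integer, we have $|\delta_T|\ge X^{-2\psi(\psi-1)}$ for all $T$. Hence $|r_T-r_U|\ge X^{-2\psi^2}$ for $T\ne U$. If $\tau_c$ is accepted with tolerance $X^{-7\psi^2}$, then Lemma~\ref{L:round} forces $\upsilon=\tau_c$. So this test decides whether $G(m)\subseteq N_c$. Running it for all $c$ again takes time $O((\psi^4n)^{1+\eps})$.

By Theorem~\ref{T:known}(i), $\ell^{k_\ell}$ is the largest $m$ for which some $c$ is accepted, and $G_\ell$ is the inverse image of the corresponding group $N_c$.
\end{proof}

\subsection{Entanglements}

For $\ell\in S$, let $C_\ell\cong\FF_{\ell^2}^\times$ be the Cartan subgroup of $G(\ell)$, and let $C_\ell^{12}$ be its subgroup of twelfth powers. Let $W_\ell$ be the inverse image of $\FF_\ell^\times C_\ell^{12}$ in $G_\ell$. The quotient $G_\ell/W_\ell$ is dihedral of order at most $24$.

Let $R$ be the product of the primes $p\le37$, and find $M$ as in Proposition~\ref{P:climb}. The integer $M$ is bounded by an absolute constant. Put
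\[
W:=\{g\in\GL_2(\ZZ_R):g\equiv I\bmod M\}\times\prod_{\ell\in S}W_\ell\times\prod_{p>37,\ p\notin S}\GL_2(\ZZ_p).
\]
This group is normalized by $G$, and its level divides $M\Lambda$. The use of ramification at $\ell$ to limit entanglements in the next proof follows \cite{Fu}.

\begin{lemma}\label{L:entangle}
We have $W\cap\SL_2(\Zhat)\subseteq G$.
\end{lemma}

\begin{proof}
For each prime $p$, put $V_p:=G\cap\GL_2(\ZZ_p)$, a normal subgroup of $G_p$. By Lemma~\ref{L:big}, $V_p\supseteq\SL_2(\ZZ_p)$ for all $p>37$ outside $S$. Fix $\ell\in S$.

We first show that $V_\ell(\ell)\supseteq C_\ell^{12}$. By Theorem~\ref{T:known}(ii), $E$ has good supersingular reduction over an extension of $\QQ_\ell$ with ramification index $e\in\{1,2,3,4,6\}$. The inertia group of this extension acts trivially on the torsion of order prime to $\ell$, so $\rho_E$ maps it into $V_\ell$. It acts tamely on $E[\ell]$, because $\ell\nmid|G(\ell)|$. Normalize the valuation of the extension to have value group $\ZZ$, and consider the Newton polygon of multiplication by $\ell$ on the formal group \cite[\S1.10]{Se72}. Either all nonzero $\ell$-torsion points have valuation $e/(\ell^2-1)$, or some have valuation $\mu/(\ell^2-\ell)$ for an integer $1\le\mu<e$. Tameness excludes the second case. So the inertia group acts on $E[\ell]$ through a cyclic group of order divisible by $(\ell^2-1)/e>2(\ell-1)$. Elements of $G(\ell)-C_\ell$ have order dividing $2(\ell-1)$. Hence this cyclic group lies in $C_\ell$ and contains $C_\ell^{12}$. In particular, $G_\ell/V_\ell$ has a normal pro-$\ell$ subgroup of index dividing $24$.

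Next we show that $V_\ell$ contains $P_1$, where $P_i:=G_\ell\cap\Gamma(\ell^i)$. Each $P_i/P_{i+1}$ is a $G(\ell)$-submodule of $\mathfrak{sl}_2(\FF_\ell)$. It is semisimple and has no nonzero invariants, so it has no nonzero coinvariants. Thus $P_i\subseteq G_\ell'P_{i+1}$ for all $i$, and $P_1\subseteq G_\ell'$. Take $x\in P_1$ and lift it to $g\in G'$. After replacing $g$ by its pro-$\ell$ part, we may assume that $g$ generates a pro-$\ell$ group. For $p\ne\ell$, the component $g_p$ then lies in $V_p$:
\begin{itemize}
\item if $p\le37$, then $g_p=I$, since $\ell\nmid p(p^2-1)$;
\item if $p>37$ and $p\notin S$, then $g_p\in\SL_2(\ZZ_p)\subseteq V_p$;
\item if $p\in S$, then $G_p/V_p$ has order prime to $\ell$ by the previous paragraph.
\end{itemize}
Since $G$ is closed, it contains $(g_p)_{p\ne\ell}$. Therefore it contains $x$.

Now take $x\in W_\ell\cap\SL_2(\ZZ_\ell)$. Its reduction is $\lambda z^{12}$ with $\lambda\in\FF_\ell^\times$ and $z\in C_\ell$. The determinant condition gives $\lambda=\pm z^{-6(\ell+1)}$, so the reduction is $\pm z^{6(1-\ell)}$. This lies in $C_\ell^{12}$, because $\ell$ is odd and $24\mid\ell^2-1$. Choose $y\in V_\ell$ with the same reduction, and replace it by its prime-to-$\ell$ part. Then $\det y=1$, so $xy^{-1}\in P_1$. Hence $W_\ell\cap\SL_2(\ZZ_\ell)\subseteq G$.

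Finally, take $x\in\Gamma(M)$ and lift it to $g\in G''$. For $\ell\in S$, the group $G_\ell/W_\ell$ is metabelian, so $g_\ell\in W_\ell\cap\SL_2(\ZZ_\ell)$. Thus $g_p\in G$ for all $p>37$, and so $x\in G$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Q}}

Run the algorithm of Proposition~\ref{P:find}. For $\ell\in S$, we next compute the field $F_\ell$ cut out by $\Gal_\QQ\to G_\ell/W_\ell$.

Take $m=\ell$ and the distinct numbers $r_T=a_T+tb_T$ found above. They are conjugate over $\QQ$, so none of them is $0$. Let $D$ and $Z$ be the images of $G_\ell$ and $W_\ell$ in $\operatorname{PGL}_2(\FF_\ell)$. Fix $T\in\calP$, and let $U$ be its image under a generator of $C_\ell$. The dihedral group $D$ acts on $\calP$ as on the vertices of a regular $\psi$-gon, with $T$ and $U$ adjacent. So $Z$ acts freely on $\calP$, and the pair $(T,U)$ has trivial stabilizer in $D$. For each coset $\alpha\in D/Z=G_\ell/W_\ell$, put
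\[
\theta_\alpha(Y):=\sum_{g\in\alpha}r_{gU}\,(Y+r_{gT})^\psi.
\]
The $\psi$ polynomials $(Y+r_{T_1})^\psi$, for $T_1\in\calP$, are linearly independent. Hence $\theta_\alpha$ determines the set of pairs $(gT,gU)$ with $g\in\alpha$, and so it determines $\alpha$. There is therefore an integer $0\le y\le24^2\psi$ for which the values $\theta_\alpha(y)$ are distinct.

For each $y$ in this range, the $\theta_\alpha(y)$ are algebraic integers of absolute value at most $2^{O(\psi n)}$, and $\sigma(\theta_\alpha(y))=\theta_{\rho_E(\sigma)\alpha}(y)$. They lie in $F_\ell$, which has degree at most $24$, so $O(\psi n)$ bits decide whether two of them are equal. We thus find a suitable $y$ in time $O((\psi^3n)^{1+\eps})$. Then $\theta_Z(y)$ generates $F_\ell$. Rounding gives its minimal polynomial. Interpolation and rounding give the automorphism of $F_\ell$ attached to each $\alpha$. These data have size $O(n^{2+\eps})$.

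The fixed field $F$ of $\rho_E^{-1}(W)$ is the compositum of $\QQ(E[M])$ and the fields $F_\ell$. By \eqref{E:Lambda}, it has degree $O(n^\eps)$. We build it one field at a time. At each stage we take as primitive element a linear combination, with small integer coefficients, of integral generators of the fields used so far. All data then keep size $O(n^{2+\eps})$. By Lemmas~\ref{L:tools}, \ref{L:abelian} and~\ref{L:division}, we obtain in time $O(n^{2+\eps})$ the fields $F$ and $L=F\cap\QQ^\ab$, the restriction map to $\Gal(L/\QQ)$, and the embedding
\[
\Gal(F/\QQ)\hookrightarrow G(M)\times\prod_{\ell\in S}G_\ell/W_\ell.
\]
Its image is $GW/W$. Different embeddings of the fields into $F$ alter this map by an inner automorphism of each factor, which only replaces $G$ by a conjugate.

With $N:=M\Lambda$, the group $(GW)(N)$ has order at most $M^42^{|S|}\Lambda^2=O(n^{2+\eps})$, so we can tabulate it and $\varphi$. By Lemmas~\ref{L:entangle} and~\ref{L:presentation}, this is a presentation of $G$. The total time is dominated by Proposition~\ref{P:find}. \qed

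\section{Working with presentations}\label{S:use}

Let $N$, $H$, $L$, $\varphi$ be a presentation of an open subgroup $G$. Take a multiple $N_1$ of $N$ and an abelian number field $L_1\supseteq L(\zeta_{N_1})$. The map $g\mapsto(g\bmod N_1,\sigma_{\det g}|_{L_1})$ sends $\GL_2(\Zhat)$ onto
\[
\calQ:=\big\{(h,\sigma)\in\GL_2(\ZZ/N_1\ZZ)\times\Gal(L_1/\QQ):\sigma(\zeta_{N_1})=\zeta_{N_1}^{\det h}\big\}.
\]
Indeed, if $(h,\sigma_v|_{L_1})\in\calQ$, then $v\equiv\det h\pmod{N_1}$, so $h$ has a lift of determinant $v$. The group $G$ is the inverse image of the subgroup of $\calQ$ defined by $h\in H$ and $\varphi(h)=\sigma|_L$. When $N_1$ and $[L_1:\QQ]$ are polynomially bounded, we can list both finite groups.

\begin{proof}[Proof of Corollary~\ref{C:invariants}]
The exceptional primes are found in the course of the algorithm. The index is computed in $\calQ$. The group $G\cap\SL_2(\Zhat)$ is the inverse image of $\ker\varphi\cap\SL_2(\ZZ/N\ZZ)$. Taking $m\mid N_1$, we also obtain $G(m)$ in time polynomial in $n$ and $m$.

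Over $\QQ$, let $N_0$ be the level of $G\cap\SL_2(\Zhat)$. By \cite[\S\S7.2, 8.3]{Zy22}, the agreeable closure is the inverse image of the group generated by $G(4N_0)$ and the scalars.

For two presentations, choose $N_1$ and $L_1$ that work for both, and try all conjugating elements of $\calQ$.
\end{proof}

\begin{remark}
Let $\theta$ be the given generator of $L$, and let $M$ be $N$ times the absolute value of the discriminant of its minimal polynomial. Then $M$ is a multiple of the level of $G$. For $p\nmid M$, the Frobenius automorphism of $L$ at $p$ is the unique $\sigma$ with $\sigma(\theta)\equiv\theta^p\pmod p$. So one can test in polynomial time whether a matrix lies in $G(M)$, if its determinant is represented by a given product of primes.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{T:level}]
Suppose that we can compute $\rad$. Then we can compute rings of integers in polynomial time \cite{BL}. Take a presentation of $G=G_E$ from Theorem~\ref{T:main}. The level of $G$ is $\prod_\ell\ell^{e_\ell}$, where $e_\ell$ is the least $e\ge0$ such that $G$ contains
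\[
U_{\ell,e}:=\{g\in\GL_2(\ZZ_\ell):g\equiv I\bmod\ell^e\}.
\]
If $\ell\nmid N[L:\QQ]$, then $e_\ell=1$ when $\ell$ ramifies in $L$, and $e_\ell=0$ otherwise. This part of the level is read off from the radical of the discriminant of $L$.

Let $\ell$ divide $N[L:\QQ]$. Put $N_1:=\lcm(N,\ell^2[L:\QQ])$ and $L_1:=L(\zeta_{N_1})$. Every $v\in\ZZ_\ell^\times$ with $v\equiv1\pmod{N_1\ZZ_\ell}$ is an $[L:\QQ]$-th power, so $\sigma_v$ fixes $L$. Hence $\ell^{e_\ell}\mid N_1$. For $\ell^e\mid N_1$, the image of $U_{\ell,e}$ in $\calQ$ consists of the $(h,\sigma)\in\calQ$ with $h\in U_{\ell,e}(N_1)$ and $\sigma$ in the inertia group at $\ell$. The inertia group consists of the $\sigma$ such that $\sigma(x)-x$ is nilpotent modulo $\ell$ for all $x$ in an integral basis of $L_1$. So we can compute $e_\ell$.

Conversely, suppose that we can compute levels over $\QQ$. Fix the non-CM curve $E_1\colon y^2+y=x^3-x^2$, and let $m_1$ be the level of $G_{E_1}$. It has a rational point of order $5$, so $-I\notin G_{E_1}$. For an integer $t\ge1$, let $E_t$ be the quadratic twist of $E_1$ by $t$, and define $\chi_t\colon\Zhat^\times\to\{\pm1\}$ by $\sigma_v(\sqrt t)=\chi_t(v)\sqrt t$. Then
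\[
G_{E_t}=\{\chi_t(\det g)\,g:g\in G_{E_1}\}.
\]
For $\ell\nmid2m_1$, we have $\GL_2(\ZZ_\ell)\subseteq G_{E_1}$. So $g\in\GL_2(\ZZ_\ell)$ lies in $G_{E_t}$ if and only if $\chi_t(\det g)=1$. Thus $\ell$ divides the level of $G_{E_t}$ exactly once if it divides $t$ to an odd power, and not at all otherwise. After treating the fixed primes dividing $2m_1$ by trial division, we obtain the factorization $t=t_0t_1^2$ with $t_0$ squarefree. We have $\rad(t)=\lcm(t_0,\rad(t_1))$ and $t_1\le\sqrt t$, so we finish by recursion.
\end{proof}

\begin{thebibliography}{Zy22}

\bibitem[BFL]{BFL} M.~Bisatt, L.~Furio and D.~Lombardo, \emph{Explicit $p$-adic Hodge theory for elliptic curves and non-split Cartan images}, arXiv:2603.04021.

\bibitem[Br]{Br} J.~Brau, \emph{Galois representations of elliptic curves and abelian entanglements}, Ph.D. thesis, Leiden University, 2015.

\bibitem[BL]{BL} J.~Buchmann and H.~W. Lenstra, Jr., \emph{Approximating rings of integers in number fields}, J. Th\'eor. Nombres Bordeaux \textbf{6} (1994).

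\bibitem[CT]{CT} A.~Cadoret and A.~Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013).

\bibitem[CP]{CP} P.~L. Clark and P.~Pollack, \emph{Pursuing polynomial bounds on torsion}, Israel J. Math. \textbf{227} (2018).

\bibitem[Du]{Du} R.~Dupont, \emph{Fast evaluation of modular functions using Newton iterations and the AGM}, Math. Comp. \textbf{80} (2011).

\bibitem[Fu]{Fu} L.~Furio, \emph{Effective bounds for adelic Galois representations attached to elliptic curves over the rationals}, arXiv:2412.10340.

\bibitem[FL]{FL} L.~Furio and D.~Lombardo, \emph{Serre's uniformity question and proper subgroups of $C_{ns}^+(p)$}, arXiv:2305.17780.

\bibitem[KLL]{KLL} R.~Kannan, A.~K. Lenstra and L.~Lov\'asz, \emph{Polynomial factorization and nonrandomness of bits of algebraic and some transcendental numbers}, Math. Comp. \textbf{50} (1988).

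\bibitem[Lan]{Lan} S.~Landau, \emph{Factoring polynomials over algebraic number fields}, SIAM J. Comput. \textbf{14} (1985).

\bibitem[Lar]{Lar} H.~Larcher, \emph{The cusp amplitudes of the congruence subgroups of the classical modular group}, Illinois J. Math. \textbf{26} (1982).

\bibitem[Lo]{Lo} D.~Lombardo, \emph{Bounds for Serre's open image theorem for elliptic curves over number fields}, Algebra Number Theory \textbf{9} (2015).

\bibitem[MW]{MW} D.~Masser and G.~W\"ustholz, \emph{Galois properties of division fields of elliptic curves}, Bull. London Math. Soc. \textbf{25} (1993).

\bibitem[NSV]{NSV} A.~Novocin, D.~Stehl\'e and G.~Villard, \emph{An LLL-reduction algorithm with quasi-linear time complexity}, Proceedings of STOC 2011.

\bibitem[Pa]{Pa} V.~Y. Pan, \emph{Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding}, J. Symbolic Comput. \textbf{33} (2002).

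\bibitem[RSZ]{RSZ} J.~Rouse, A.~V. Sutherland and D.~Zureick-Brown, \emph{$\ell$-adic images of Galois for elliptic curves over $\QQ$}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[Se68]{Se68} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Se72]{Se72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972).

\bibitem[St]{St} R.~P. Stauduhar, \emph{The determination of Galois groups}, Math. Comp. \textbf{27} (1973).

\bibitem[Su]{Su} A.~V. Sutherland, \emph{Computing images of Galois representations attached to elliptic curves}, Forum Math. Sigma \textbf{4} (2016).

\bibitem[Tu]{Tu} G.~C. Turcas, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.

\bibitem[Ve]{Ve} J.~V\'elu, \emph{Isog\'enies entre courbes elliptiques}, C. R. Acad. Sci. Paris S\'er. A \textbf{273} (1971).

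\bibitem[Zy22]{Zy22} D.~Zywina, \emph{Explicit open images for elliptic curves over $\QQ$}, arXiv:2206.14959.

\bibitem[Zy24]{Zy24} D.~Zywina, \emph{Open image computations for elliptic curves over number fields}, arXiv:2403.16147.

\end{thebibliography}

\end{document}
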